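# Solving the Survivable Network Design LP in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds a feasible $(1+\varepsilon)$-approximate solution to the cut LP of survivable network design in time $N^{1+o(1)}/\varepsilon^2$, where $N$ is the input size. It allows arbitrary pairwise requirements, Steiner vertices and upper bounds on the variables. Previous algorithms for this LP take at least quadratic time, and near-linear time was known only for uniform spanning requirements. As a consequence, the optimal network cost can be estimated within a factor $2+\varepsilon$ in almost-linear time. We also construct, in almost-linear time, an integral network that meets every requirement and has polylogarithmic approximation ratio.

## 1. Introduction

An instance of the *survivable network design problem* (SNDP) consists of an undirected multigraph $G=(V,E)$, costs $c_e\ge0$, bounds $u_e\ge 0$, and a list of *demands* $(s,t,r)$. We must buy at most $u_e$ copies of each edge, at minimum cost, so that every demand has $r$ edge-disjoint $s$–$t$ paths. The case $u\equiv1$ is the usual subgraph version.

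Let $f(S)$ be the largest requirement of a demand separated by $S\subseteq V$, or $0$ if there is none. The cut relaxation is

$$\mathrm{LP}=\min_{x\in P}c\cdot x,\qquad P=\{x\in[0,u]:\ x(\delta(S))\ge f(S)\ \text{ for all }S\subseteq V\}.$$

Write $n=|V|$ and $m=|E|$. Let $k$ be the largest requirement, $q$ the number of *terminals* (endpoints of demands), and $N$ the total number of vertices, edges and demands. We assume that $u\in P$ and that all data are integers bounded by $N^{O(1)}$.

### Previous work

Jain [Jai01] proved that the integral optimum is at most $2\,\mathrm{LP}$. His LP-rounding algorithm still has the best known approximation ratio for SNDP.

**The general LP.** Approximation schemes were given by Fleischer [Fle04], Garg and Khandekar [GK04], and Feldmann, Könemann, Pashkovich and Sanità [FKPS16]. See also [GK02] for Steiner forest. The best bounds use $\tilde O(m/\varepsilon^2)$ separation steps, so they remain quadratic even with almost-linear-time Gomory–Hu trees. To our knowledge, no almost-linear-time scheme was known even for the Steiner forest LP.

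**Uniform requirements.** Chekuri and Quanrud [CQ17] obtained time $\tilde O(m/\varepsilon^2)$ for the Held–Karp bound. Chalermsook, Huang, Nanongkai, Saranurak, Sukprasert and Yingchareonthawornchai [CHN+22] obtained the same time for the $k$-edge-connected spanning subgraph ($k$ECSS) LP. See [KWY24] for parallel algorithms. These methods use the structure of near-minimum *global* cuts, of which there are polynomially many. In SNDP, a single demand can have exponentially many minimum cuts. The authors of [CHN+22] pose a fast 2-approximation for SNDP as a goal and name solving its LP as the first of two obstacles.

**Integral solutions.** The primal–dual method gives ratio $O(\log 2k)$ in polynomial time [GGP+94]. For $k\ge2$ it gives ratio $2k-1$ in time $\tilde O(k^2n^2)$ [GGW98]. Near-linear time is known for Steiner forest [CHLP01], which by scaling gives ratio $O(\log 2k)$ when edges may be bought without limit. Zhou [Zho26] recently gave a 2-approximation for $k$ECSS in time $\tilde O(km+k^4n)$. We know of no almost-linear-time algorithm with polylogarithmic ratio for general SNDP.

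### Results

**Theorem 1.** For every $\varepsilon\in(0,1]$, a deterministic algorithm finds $x\in P$ with $c\cdot x\le(1+\varepsilon)\mathrm{LP}$ in time $N^{1+o(1)}/\varepsilon^2$. It performs $\varepsilon^{-2}\log^{O(1)}N$ minimum-cost flow and Gomory–Hu tree computations on graphs of size $O(N)$, and $\tilde O(N/\varepsilon^2)$ other work.

The output satisfies all constraints exactly, and the time has no polynomial dependence on $k$.

Exact flow computations cannot be avoided. Give all edges of a capacitated graph cost zero, impose one demand $(s,t,r)$, and add an edge $st$ with cost $1$ and bound $r$. Then $\mathrm{LP}=0$ exactly when the original graph has an $s$–$t$ flow of value $r$.

**Corollary 2.** In deterministic time $N^{1+o(1)}/\varepsilon^2$ one can compute:

1. the optimal SNDP cost within a factor $2+\varepsilon$;
2. within a factor $1+\varepsilon$, the Held–Karp bound of the shortest-path metric on any given subset of the vertices.

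Part 1 follows from Theorem 1 and Jain's bound. For part 2, the Held–Karp bound equals the cut LP with requirement 2 within the subset and $u\equiv2$ [GB93].

**Theorem 3.** A deterministic algorithm finds an integral $x\in P$ of cost $O(\log q\cdot\log 2k)\cdot\mathrm{LP}$ in time $N^{1+o(1)}$.

Theorem 1 removes the first obstacle of [CHN+22] for all of SNDP. Theorem 3 is only partial progress on the second obstacle, fast rounding. We do not construct a $(2+\varepsilon)$-approximate *network* in almost-linear time.

### Approach

The proof of Theorem 1 has three parts.

- **Reduction to chains (Section 3).** Any vector can be made feasible by satisfying $O(\log^2N)$ adaptively chosen *chain systems*. Each chain is a single-commodity flow problem. The idea is to bound the deficiency of every set by a multiple of the square root of its size. Strict concavity makes the sets that nearly attain a tangent bound almost equal in size, and a Gomory–Hu tree then orders their demands.
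- **Boosting (Section 4).** A polylogarithmic approximation to the cost of repairing a vector, certified by a valid inequality, is enough to solve the LP within $1+\varepsilon$. This is multiplicative weights in the spirit of boosting for transshipment [She17, Zuz23].
- **Isolating potentials (Section 5).** We certify the repair cost of all chains at once. For this we extend the isolating cuts lemma [LP20, AKT21] from minimum cuts to the dual potentials of minimum-cost flows.

Gomory–Hu trees were used for separation in [GGW98]. Our chains play a role like that of halo families in connectivity augmentation [FL12].

## 2. Preliminaries

Demands are unordered, so $(s,t,r)$ may also be written $(t,s,r)$. We use the following known facts.

**F1.** The cut function $g$ of a nonnegatively weighted undirected graph is submodular and posimodular:

$$g(A)+g(B)\ge g(A\cap B)+g(A\cup B),\qquad g(A)+g(B)\ge g(A\setminus B)+g(B\setminus A).$$

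**F2** [AKL+25], following [ALPS23]. A Gomory–Hu tree of a graph with polynomially bounded integer weights can be computed deterministically in almost-linear time. Root it, and write $v^+$ for the parent of $v$ and $X_v$ for the vertex set of the subtree at $v$. Then $g(Z)\ge g(X_v)$ whenever $Z$ contains exactly one of $v,v^+$.

Given this tree, we can find in $\tilde O(N)$ time a demand of maximum requirement separated by each $X_v$. Scan the demands by decreasing requirement, and use union–find to label the unlabelled edges on each tree path.

**F3** [BCK+23], following [CKL+22]. An integral minimum-cost flow with polynomially bounded integer data can be computed deterministically in almost-linear time.

The same holds for the dual problem: minimize a linear function of node potentials $\varphi$ plus terms $a(\varphi(i)-\varphi(j)-b)_+$ with $a\ge0$, subject to difference constraints and bounds. Optimal potentials are distances in the residual graph. They can be read off from one further minimum-cost flow that sends a unit from an auxiliary source to every node.

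**F4** (Hedge [FS97]). For adaptively chosen $g_1,\dots,g_T\in[0,1]^E$, multiplicative weights produces distributions $\mu_t$ on $E$, each depending only on earlier vectors, such that

$$\max_e\sum_t g_t(e)\le\sum_t\mu_t\cdot g_t+2\sqrt{T\ln 2m}.$$

**F5** (Locking theorem [KL78]; see also [IKN98]). Let $y$ be edge capacities, $A$ a vertex set, and $\mathcal L$ a laminar family of subsets of $A$. There is a weighted family of simple paths with ends in $A$, loading each edge $e$ by at most $y_e$, with the following property. For every $B\in\mathcal L$, the paths with exactly one end in $B$ have total weight $\min\{y(\delta(W)):W\cap A=B\}$.

**Precision.** We may assume $1/\varepsilon\le N^{O(1)}$, since otherwise the LP can be solved exactly within the claimed time. Fix a sufficiently large power of two $M=N^{O(1)}$. A *grid point* is a vector in $[0,u]$ whose entries are multiples of $1/M$. Every flow or cut instance below has polynomially bounded integer data after scaling.

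## 3. Reduction to chain systems

A *chain* $C$ is a list of oriented demands $(s_1,t_1,r_1),\dots,(s_p,t_p,r_p)$, with repetitions allowed. The vertices $s_i$ are its *sources*. A *chain system* is a collection of chains of total length at most $n$ whose source sets are pairwise disjoint. Sources of the other chains are *foreign* to $C$.

A pair $(S,i)$ is *admissible* for $C$ if

$$s_1,\dots,s_i\in S,\qquad t_i,\dots,t_p\notin S,\qquad S\text{ contains no foreign source}.$$

A vector $y\in[0,u]$ *satisfies* $C$ if $y(\delta(S))\ge r_i$ for every admissible $(S,i)$. It satisfies the system if it satisfies every chain. An admissible set separates $s_i$ from $t_i$, so every $y\in P$ satisfies every chain system.

Write $\operatorname{def}_x(S)=f(S)-x(\delta(S))$.

**Proposition 4.** There is a procedure with $O(\log^2N)$ rounds that starts from any grid point $x$. In each round it uses one Gomory–Hu tree to construct a chain system, and $x$ is then replaced by an arbitrary grid point $x'\ge x$ satisfying that system. At the end,

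$$\operatorname{def}_x(S)\le2000\sqrt n/M\quad\text{for all }S.$$

If all the vectors are integral, only $O(\log q\cdot\log2k)$ of the systems are nonempty.

### 3.1 Tight sets have nearly equal size

Let $w(S)$ be the number of terminals in $S$. The procedure maintains a number $D>0$ such that

$$\operatorname{def}_x(S)\le D\sqrt{w(S)}\qquad\text{for all }S\subseteq V. \tag{1}$$

This holds initially with $D=k$, and increasing $x$ preserves it.

Fix a scale $\lambda\ge1$, and put $L=\lambda^2$ and $H=D\lambda$. Weight $G$ by $x$, and join a new vertex $\rho$ to every terminal by an edge of weight $H/(2L)$. For $S\subseteq V$, the cut function of the enlarged graph is

$$g(S)=x(\delta(S))+\frac{H}{2L}\,w(S).$$

Suppose $S$ separates a demand of requirement $r$, and let $\omega=\sqrt{w(S)/L}$. Then (1) gives

$$g(S)+\frac H2-r\ \ge\ \frac H2(1+\omega^2)-H\omega\ =\ \frac H2(1-\omega)^2\ \ge\ 0. \tag{2}$$

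Call $(S;s,t,r)$ a *$\tau$-tight pair* if $(s,t,r)$ is a demand, $s\in S$, $t\notin S$, and $g(S)+H/2-r\le\tau$. Call $S$ *$\tau$-tight* if it belongs to such a pair. Call $S$ *small* if $w(S)\le0.4L$. For $\tau\le H/200$, inequality (2) implies:

- **(T1)** Every $\tau$-tight set has $0.81L\le w(S)\le1.21L$.
- **(T2)** No small set is $2\tau$-tight.

### 3.2 One round

Fix $\tau\le H/200$. Compute a Gomory–Hu tree of the enlarged graph, rooted at $\rho$. To each $\tau$-tight subtree $X$ assign a *witness*: a demand of maximum requirement separated by $X$, oriented so that its source lies in $X$.

By (T1), a tight subtree cannot contain two disjoint tight subtrees. The tight subtrees therefore form nested sequences $X_1\subsetneq\dots\subsetneq X_p$, and sets in different sequences are disjoint. The witnesses of each sequence, in this order, form a chain. These chains are the system for this round.

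Call a $\tau$-tight pair $(S;s,t,r)$ *visible* if some vertex $v$ satisfies

$$v\in S,\qquad v^+\notin S,\qquad s\in X_v,\qquad t\notin X_v.$$

**Lemma 5.** If $y$ satisfies this chain system and $(S;s,t,r)$ is a visible $\tau$-tight pair, then $y(\delta(S))\ge r$.

*Proof.* Take $v$ as in the definition and let $X=X_v$. By F2, $g(X)\le g(S)$. Since $X$ separates $s$ from $t$, it is $\tau$-tight and its witness has requirement at least $r$. By (2), $g(X)\ge r-H/2\ge g(S)-\tau$. Hence

$$g(Z)\ge g(S)-\tau\quad\text{whenever $Z$ contains exactly one of }v,v^+. \tag{3}$$

The set $S\cup X$ contains $v$ and not $v^+$, so $g(S\cup X)\ge g(X)$. Submodularity gives $g(S\cap X)\le g(S)$. Thus $S\cap X$, which separates $s$ from $t$, is $\tau$-tight. Applying (T1) to $S$, $X$ and $S\cap X$, we obtain

$$\text{every subset of $S\setminus X$ or of $X\setminus S$ is small.} \tag{4}$$

Let $X'$ be any tight subtree, with witness $(s',t',r')$. We show that

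- $s'\in S$ if $X'\subseteq X$;
- $t'\notin S$ if $X'\supseteq X$;
- $s'\notin S$ if $X'\cap X=\emptyset$.

These statements say that $S$ is admissible at the position of $X$ in its chain, which proves the lemma.

*Case $X'\subsetneq X$.* The set $S\setminus X'$ contains $v$ and not $v^+$. By (3) and posimodularity, $g(X'\setminus S)\le g(X')+\tau$. If $s'\notin S$, then $X'\setminus S$ separates $s'$ from $t'$ and is $2\tau$-tight. This contradicts (4) and (T2).

*Case $X'\supsetneq X$.* The set $X'\setminus S$ contains $v^+$ and not $v$. By (3) and posimodularity, $g(S\setminus X')\le g(X')+\tau$. If $t'\in S$, then $S\setminus X'$ is small and $2\tau$-tight, a contradiction.

*Case $X'\cap X=\emptyset$.* Here $v^+\notin X'$, so $S\cup X'$ contains $v$ and not $v^+$. By (3) and submodularity, $g(S\cap X')\le g(X')+\tau$. If $s'\in S$, then $S\cap X'$ is small and $2\tau$-tight, a contradiction.

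*Case $X'=X$.* Now $r'\ge r$. By (T2), we reach a contradiction if we find a small set $Z$ that separates $s'$ from $t'$ and has $g(Z)\le g(S)$.

Suppose $s'\notin S$. The tree path from $s'$ up to $v$ contains an edge $aa^+$ with $a\notin S$ and $a^+\in S$. By F2, $g(S\setminus X_a)\ge g(X_a)$. By posimodularity, $Z=X_a\setminus S\subseteq X\setminus S$ is such a set.

Suppose $t'\in S$. The tree path from $v^+$ to $t'$ avoids $X$, and it has a step from some $a\notin S$ to some $b\in S$.

- If $a=b^+$, then $X_b$ contains $t'$ and is disjoint from $X$. By F2, $g(S\cup X_b)\ge g(X_b)$. Take $Z=S\cap X_b$.
- If $b=a^+$, then $X_a\supseteq X$ and $t'\notin X_a$. By F2, $g(X_a\setminus S)\ge g(X_a)$. Take $Z=S\setminus X_a$.

In both cases $t'\in Z\subseteq S\setminus X$, and F1 gives $g(Z)\le g(S)$. ∎

### 3.3 Two rounds remove all tight sets

**Lemma 6.** Keep $D$ and $\lambda$ fixed. Run one round with $\tau=H/200$, and then one with $\tau=H/400$. Afterwards no set is $(H/400)$-tight.

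*Proof.* Let $x^1\le x^2\le x^3$ be the successive vectors. A pair that is tight at $x^3$ is also tight at $x^2$, and a pair with $x^3(\delta(S))\ge r$ is not tight at $x^3$. By Lemma 5, it therefore suffices to show that every $(H/400)$-tight pair $(S;s,t,r)$ at $x^2$ is visible in the second tree.

The path from $s$ to $t$ in that tree has a step from some $a\in S$ to some $b\notin S$. If $b=a^+$, the pair is visible.

Otherwise $Y=X_b$ contains $t$ but not $s$, and $g(Y)\le g(S)$ at $x^2$. Put $S_1=S\setminus Y$ and $S_2=Y\setminus S$. These sets are disjoint, with $s\in S_1$ and $t\in S_2$. Posimodularity gives

$$g(S_1)+g(S_2)\le2g(S)\le2(r-H/2)+H/200.$$

By (2), each summand is at least $r-H/2$. Hence $(S_1;s,t,r)$ and $(S_2;t,s,r)$ are both $(H/200)$-tight at $x^2$, and therefore also at $x^1$.

The lowest common ancestor of $s$ and $t$ in the *first* tree lies outside at least one of $S_1,S_2$. By symmetry, say it lies outside $S_1$. The path from $s$ up to this ancestor then leaves $S_1$, so $(S_1;s,t,r)$ was visible in the first round. Lemma 5 gives $x^2(\delta(S_1))\ge r$, contradicting its tightness at $x^2$. ∎

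*Proof of Proposition 4.* After the two rounds at scale $\lambda$, consider a set $S$ with $f(S)>0$ and $\omega=\sqrt{w(S)}/\lambda\in[1,1.05]$. Lemma 6 gives

$$\operatorname{def}_x(S)<H\omega+\frac H2(\omega-1)^2-\frac H{400}\le H\omega-\frac H{800}\le\Bigl(1-\frac1{840}\Bigr)D\sqrt{w(S)}.$$

Define $\lambda_0=1$ and $\lambda_{j+1}=\lambda_j+\lfloor\lambda_j\rfloor/20$. The first $O(\log q)$ intervals $[\lambda_j,1.05\lambda_j]$ cover $[1,\sqrt q]$. A *phase* runs the two rounds at each of these scales. It then replaces $D$ by $(1-1/840)D$, rounded up to a multiple of $1/M$. This preserves (1).

While $D>2000/M$, each phase decreases $D$ by a constant factor. We stop once $D\le2000/M$, after $O(\log N)$ phases.

Finally, suppose $x$ is integral and the current system is nonempty. A tight set $S$ has $\operatorname{def}_x(S)\ge H/2-\tau>H/3$, so $H<3k$. Its deficiency is a positive integer, and it is at most $1.1H$ by (1) and (T1). Thus $D\lambda=H\in[1/1.1,\,3k]$. For each $\lambda$, this holds in only $O(\log2k)$ phases. ∎

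## 4. From approximate certificates to near-optimal repair

Let $Q$ be either $P$ or the set of vectors satisfying a chain system. Then $u\in Q$, and $Q$ is closed upwards within $[0,u]$. In Sections 4 and 5 we assume $c_e\ge1$; Section 6 handles zero costs. Define the *repair cost*

$$d_Q(x)=\min\{c\cdot(y-x):\ y\in Q,\ y\ge x\}.$$

An *$(\alpha,\zeta)$-oracle* for $Q$ takes a grid point $x$ and returns a vector $\ell\in[0,c]$ and a number $b\ge0$ such that

$$\ell\cdot(y-x)\ge b\ \text{ for all }y\in Q,\qquad\text{and}\qquad d_Q(x)\le\alpha b+\zeta. \tag{5}$$

The first inequality must hold even for vectors $y$ that do not dominate $x$. We always take $\alpha\ge1$, and take $\zeta$ to be a multiple of $1/M$ with $\zeta\ge2c(E)/M$.

**Lemma 7.** Given an $(\alpha,\zeta)$-oracle, a grid point $x$ and $\eta\in(0,1/2]$, one can find a grid point $y\in Q$ with $y\ge x$ and

$$c\cdot(y-x)\le(1+2\eta)\,d_Q(x)+O\bigl(\zeta\,(c(E)+\log N)\bigr).$$

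This takes $O(\alpha^2\eta^{-2}\log^3N)$ oracle calls and $\tilde O(m)$ additional time per call.

*Proof.* We may set $\ell_e=0$ whenever the queried point has value $u_e$ on $e$. This preserves (5), because $y_e\le u_e$ for all $y\in Q$.

For a budget $B$, run Hedge for $T=\lceil4\alpha^2\eta^{-2}\ln2m\rceil$ steps. Step $t$ is as follows.

1. Put $z_t(e)=B\mu_t(e)/c_e$.
2. Round each entry of $x+z_t$ up by at most $2/M$ to a multiple of $1/M$, and cap it at $u_e$. Call the result $x_t$. This needs $\mu_t$ only to inverse-polynomial accuracy.
3. Query the oracle at $x_t$ to obtain $(\ell_t,b_t)$, and give Hedge the vector $g_t(e)=\ell_t(e)/c_e$.

The run *succeeds* if some $b_t\le\eta B/\alpha$. For such a $t$,

$$c\cdot(x_t-x)\le B+\zeta,\qquad d_Q(x_t)\le\eta B+\zeta.$$

We claim that the run succeeds whenever $B\ge d_Q(x)$. Let $x+z^*$ be an optimal repair. On the support of $\ell_t$ we have $x_t\ge x+z_t$, so (5) gives $b_t\le\ell_t\cdot(z^*-z_t)$. Since $z^*\ge0$ and $c\cdot z^*\le B$, fact F4 yields

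$$\sum_tb_t\le B\Bigl(\max_e\sum_tg_t(e)-\sum_t\mu_t\cdot g_t\Bigr)\le T\eta B/\alpha.$$

This proves the claim.

Binary search over multiples of $\zeta$, keeping a successful upper endpoint, finds a successful $B$ such that either $B=\zeta$ or the run with $B-\zeta$ fails. Then $B\le d_Q(x)+\zeta$. So $O(\log N)$ runs give a grid point $x'\ge x$ with

$$c\cdot(x'-x)\le d_Q(x)+2\zeta,\qquad d_Q(x')\le\eta\,d_Q(x)+2\zeta.$$

Repeat from $x'$. After $j$ repetitions the repair cost is at most $\eta^jd_Q(x)+4\zeta$, which is at most $5\zeta$ for some $j=O(\log N)$. Now add $5\zeta$ to every coordinate and cap at $u$. Since $c_e\ge1$, the result dominates an optimal repair and so lies in $Q$. The total cost is at most $d_Q(x)/(1-\eta)+6j\zeta+5\zeta c(E)$. ∎

## 5. An oracle for chain systems

Fix a chain system with feasible set $Q$, and a grid point $x$. Let $d_C(x)$ be the minimum cost of raising $x$ so that it satisfies the single chain $C$ of this system. Taking the coordinatewise maximum of these repairs shows that

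$$d_Q(x)\le\sum_Cd_C(x). \tag{6}$$

### 5.1 Dual potentials

For $a\ge0$ define

$$\psi_e(a)=x_e\min(a,c_e)+u_e(a-c_e)_+.$$

This function is convex and nondecreasing, with $\psi_e(0)=0$. In particular, it is superadditive. For $\pi:V\to\mathbb R$ and an edge $e=vv'$, put $\nabla_e\pi=|\pi(v)-\pi(v')|$. The *energy* of $\pi$ is $\mathcal E(\pi)=\sum_e\psi_e(\nabla_e\pi)$. Convexity of $a\mapsto\psi_e(|a|)$ gives, edge by edge,

$$\mathcal E(\min(\pi,\varphi))+\mathcal E(\max(\pi,\varphi))\le\mathcal E(\pi)+\mathcal E(\varphi). \tag{7}$$

A *potential* for $C$ consists of a function $\pi:V\to\mathbb R_{\ge0}$ and numbers $\theta_1\ge\dots\ge\theta_p\ge\theta_{p+1}=0$ such that

$$\pi(s_i)\ge\theta_i,\qquad\pi(t_i)\le\theta_{i+1},\qquad\pi=0\text{ on foreign sources}.$$

Its *height* is $\max\pi$, and its *value* is

$$\operatorname{val}(\pi,\theta)=\sum_ir_i(\theta_i-\theta_{i+1})-\mathcal E(\pi).$$

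**Lemma 8.**

(a) Given a potential for $C$, let $\ell_e=\min(\nabla_e\pi,c_e)$. Every $y$ satisfying $C$ has $\ell\cdot(y-x)\ge\operatorname{val}(\pi,\theta)$.

(b) Some potential of height at most $2nc_{\max}$ has value at least $d_C(x)$, where $c_{\max}=\max_e c_e$.

*Proof.* (a) For $\xi\in[\theta_{i+1},\theta_i)$, the pair $(\{\pi>\xi\},i)$ is admissible. Hence

$$\sum_ir_i(\theta_i-\theta_{i+1})\le\int_0^\infty y(\delta(\{\pi>\xi\}))\,d\xi=\sum_ey_e\nabla_e\pi\le\ell\cdot y+\sum_eu_e(\nabla_e\pi-c_e)_+.$$

Subtract $\mathcal E(\pi)$ from both sides.

(b) Dualize the cut constraints, keeping the bounds $x\le y\le u$. LP duality gives multipliers $\beta_{S,i}\ge0$ on the admissible pairs with

$$d_C(x)=\sum_{S,i}\beta_{S,i}\,r_i-\sum_e\psi_e\Bigl(\sum_{(S,i):\,e\in\delta(S)}\beta_{S,i}\Bigr).$$

Set $\pi(v)=\sum_{(S,i):\,v\in S}\beta_{S,i}$ and $\theta_i=\sum_{(S,j):\,j\ge i}\beta_{S,j}$. Admissibility makes this a potential. Also $\nabla_e\pi$ is at most the argument of $\psi_e$ above, so the value is at least $d_C(x)$.

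To bound the height, suppose two consecutive values $a<b$ among the numbers $\pi(v)$ and $\theta_1,\dots,\theta_{p+1}$ have $\Delta=b-a-c_{\max}>0$. Lower all values that are at least $b$ by $\Delta$. The energy falls by $\Delta\,u(\delta(S))$, where $S=\{\pi>a\}$. The sum $\sum_i r_i(\theta_i-\theta_{i+1})$ falls by $\Delta r_i$ if $\theta_{i+1}\le a<\theta_i$ for some $i$, and is otherwise unchanged. In the former case $(S,i)$ is admissible, so $u(\delta(S))\ge r_i$. Thus the value does not decrease. There are at most $2n$ gaps to shrink in this way. ∎

### 5.2 Isolating the potentials

Solving one flow problem on all of $G$ for each chain would be too slow. We show that the upper halves of optimal potentials can be confined to disjoint regions.

Give the chains distinct binary labels of length $O(\log n)$, and fix $R>0$. For each bit position $j$, compute a function $\varphi_j:V\to[0,R]$ of minimum energy subject to two conditions: it equals $R$ on the sources of chains with bit $1$, and it equals $0$ on all other sources.

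For a chain $C$, let $\varphi_j^C=\varphi_j$ if its $j$th bit is $1$, and $\varphi_j^C=R-\varphi_j$ otherwise. In both cases $\varphi_j^C$ has minimum energy given its values on the sources. Define the *cell*

$$U_C=\{v:\ \varphi_j^C(v)>R/2\text{ for every }j\}.$$

The cells are pairwise disjoint, because any two labels differ in some bit.

Let $\Gamma_C(R)$ be the maximum value of a potential for $C$ of height at most $R$. Let $\Lambda_C(R)\ge0$ be the same maximum over potentials that vanish outside $U_C$.

**Lemma 9.** $\Gamma_C(R)\le\Gamma_C(R/2)+\Lambda_C(R)$.

*Proof.* Let $(\pi,\theta)$ attain $\Gamma_C(R)$, and let $\varphi=\varphi_j^C$. The function $\max(\pi,\varphi)$ has values in $[0,R]$ and agrees with $\varphi$ on all sources. Its energy is therefore at least $\mathcal E(\varphi)$. By (7), $\mathcal E(\min(\pi,\varphi))\le\mathcal E(\pi)$.

Since $\varphi=R$ on the sources of $C$, the pair $(\min(\pi,\varphi),\theta)$ is again a potential, and it is again optimal. Doing this for every $j$, we may assume that $\pi\le R/2$ outside $U_C$.

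Apply each of the maps $a\mapsto\min(a,R/2)$ and $a\mapsto(a-R/2)_+$ to all entries of $(\pi,\theta)$. Both maps are monotone and fix $0$, so we obtain two potentials. The first has height at most $R/2$, and the second vanishes outside $U_C$. Their $\theta$-vectors sum to $\theta$, and their gradients on each edge sum to $\nabla_e\pi$. By superadditivity of $\psi_e$, their values sum to at least $\operatorname{val}(\pi,\theta)$. ∎

**Proposition 10.** Every chain system has an $(O(\log N),\zeta_0)$-oracle, where $\zeta_0=(2c(E)+nk)/M$. One call takes $O(\log^2N)$ minimum-cost flow computations of size $O(N)$.

*Proof.* Let $R$ range over the powers of two from $1/M$ up to the first one that is at least $2nc_{\max}$. There are $O(\log N)$ such scales.

For each $R$, compute the functions $\varphi_j$ and then potentials attaining all the $\Lambda_C(R)$. These problems have the form in F3. The problem for $\Lambda_C(R)$ involves only the chain $C$ and the edges incident to $U_C$. The cells are disjoint, so together these problems form one instance of size $O(N)$.

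Since $\Gamma_C(R)\le kR$, inequality (6) and Lemmas 8(b) and 9 give

$$d_Q(x)\le\frac{nk}{M}+\sum_R\sum_C\Lambda_C(R).$$

Choose $R$ to maximize $\sum_C\Lambda_C(R)$. Let $\ell^C$ be the vector that Lemma 8(a) associates with the potential attaining $\Lambda_C(R)$. Return

$$\ell=\tfrac12\sum_C\ell^C,\qquad b=\tfrac12\sum_C\Lambda_C(R).$$

Each edge meets at most two cells, so $\ell\le c$. Lemma 8(a) gives the first condition of (5), and the bound on $d_Q(x)$ above gives the second. ∎

## 6. Proof of Theorem 1

Let $x^0$ equal $u$ on the zero-cost edges and $0$ elsewhere. Change the zero costs to $1$. Those coordinates of $x^0$ cannot increase, so $d_P(x^0)$ under the new costs equals the original $\mathrm{LP}$. Because the data are integral, either $x^0\in P$ or $\mathrm{LP}\ge1$.

**An oracle for $P$.** Given a grid point $x$, run Proposition 4 from $x$. In round $j$, let $x_j$ be the current point and $Q_j$ the feasible set of the chain system. Call the oracle of Proposition 10 at $x_j$ and record its answer $(\ell_j,b_j)$. Then apply Lemma 7 to $Q_j$ with $\eta=1/2$. This gives $x_{j+1}\in Q_j$ with

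$$c\cdot(x_{j+1}-x_j)\le O(\log N)\,b_j+O\bigl(\zeta_0(c(E)+\log N)\bigr).$$

After the last round, return the recorded pair with the largest $b_j$.

For every $y\in P$ we have $y\in Q_j$. Since $x_j\ge x$ and $\ell_j\ge0$,

$$\ell_j\cdot(y-x)\ge\ell_j\cdot(y-x_j)\ge b_j.$$

This is the first condition of (5).

For the second condition, add $2000\sqrt n/M$ to every coordinate of the final point and cap at $u$. In each cut, either some edge receives the full increment or all edges are at their bounds. The result therefore lies in $P$. Summing over the $O(\log^2N)$ rounds gives

$$d_P(x)\le O(\log^3N)\max_jb_j+\zeta_1,$$

where $\zeta_1\le N^{a}(\log M)^{O(1)}/M$ for a constant $a$ independent of $M$. We have built an $(O(\log^3N),\zeta_1)$-oracle for $P$. Each call uses $\log^{O(1)}N$ flow and Gomory–Hu computations.

**The algorithm.** Apply Lemma 7 to $P$ with this oracle, starting from $x^0$, with $\eta=\varepsilon/4$. Choose $M$ large enough that the additive error is at most $\varepsilon/2$. We obtain $y\in P$ whose original cost is at most $(1+\varepsilon/2)\mathrm{LP}+\varepsilon/2$.

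If this cost is below $1$, then $\mathrm{LP}=0$ and we return $x^0$. Otherwise $\mathrm{LP}\ge1$, and $y$ is a $(1+\varepsilon)$-approximation. There are $\varepsilon^{-2}\log^{O(1)}N$ oracle calls, so F2 and F3 give the running time. ∎

## 7. Integral solutions

We now use the original costs. The next proposition rounds an entire chain system through a single flow network.

**Proposition 11.** Given a chain system and a grid point $y$ satisfying it, one can find in time $N^{1+o(1)}$ an integral $z\in[0,u]$ that satisfies it and has $c\cdot z\le4\,c\cdot y$.

*Proof.* **Nested cuts.** Place the chains at the leaves of a balanced binary tree, and write $\nu^+$ for the parent of a node $\nu$. Let $A$ be the set of all sources, and $A_\nu$ the set of sources of the chains below $\nu$. We construct sets $W_\nu$ such that:

- $W_\nu$ minimizes $y(\delta(W))$ subject to $W\cap A=A_\nu$;
- the sets of two siblings are disjoint and lie inside the set of their parent.

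Take $V$ at the root. By submodularity, intersecting a minimizer for $\nu$ with $W_{\nu^+}$ gives another minimizer. We can therefore compute one with $V\setminus W_{\nu^+}$ contracted. By posimodularity, we may replace the minimizers of two siblings by their two set differences. Each level of the tree consists of minimum cut problems of total size $O(N)$. A similar recursion appears in [IKN98].

**The network.** For each chain $C$, create a copy of $W_C$, called its *core*. For each non-root node $\nu$, create a copy of $W_{\nu^+}\setminus W_\nu$, called its *ring*.

The *tower* of $C$ is the following sequence of blocks: the core of $C$, the ring of $C$, the ring of its parent, and so on upwards. A tower contains exactly one copy of each vertex of $G$. Two towers that share a ring agree from that ring onwards.

Add a sink $\bot$ and the following arcs. Unless stated otherwise, arcs have infinite capacity and zero cost.

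1. For each edge $e$, each orientation $(a,b)$ of it, and each copy of $a$, add an arc to the copy of $b$ in the same block or in a later block of the tower, if there is one. This arc has capacity $u_e$ and cost $c_e$.
2. Add an arc to $\bot$ from every copy of a source that lies in a ring.
3. For each chain, add nodes $h_1,\dots,h_p$, put $h_{p+1}=\bot$, and give $h_1$ supply $k$. Add arcs $h_i\to h_{i+1}$ of capacity $k-r_i$, and arcs $h_{i+1}\to h_i$ for $i<p$. Using the copies in the core, add arcs $h_i\to s_i$, and add $t_i\to h_{i+1}$ whenever $t_i\in W_C$.

Each vertex has $O(\log n)$ copies, so the network has size $O(N\log N)$. Compute an integral minimum-cost flow sending all supply to $\bot$. Let $z_e$ be the smaller of $u_e$ and the total flow on the copies of $e$.

**The vector $z$ satisfies the system.** Fix a chain $C$ and an admissible pair $(S,i)$. Let $K$ consist of $h_1,\dots,h_i$ and the copies of the vertices of $S$ in the tower of $C$. Then $K$ contains supply $k$ and does not contain $\bot$.

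All sources in the rings of this tower are foreign to $C$. By admissibility, the only arcs leaving $K$ are therefore $h_i\to h_{i+1}$ and at most one copy of each edge of $\delta(S)$. Each such copy of $e$ carries at most $z_e$. Hence $k\le(k-r_i)+z(\delta(S))$, as required.

**A feasible flow of cost at most $4\,c\cdot y$ exists.** For a chain $C$, consider its nodes $h_i$ and its core. Merge everything outside $W_C$ into $\bot$, and use capacities $y_e$ in place of $u_e$. Every finite cut separating $h_1$ from $\bot$ has the form $\{h_1,\dots,h_i\}\cup S$ with $(S,i)$ admissible. Its capacity is $k-r_i+y(\delta(S))\ge k$.

So the supply of $C$ can be routed to $\bot$ or out of the core, using at most $y_e$ on each edge. Each edge meets at most two cores, so these flows cost at most $2\,c\cdot y$ in total.

It remains to carry the flow that leaves the cores to $\bot$. Apply F5 to $y$ and the sets $A_\nu$. The paths with exactly one end in $A_\nu$ have total weight $y(\delta(W_\nu))$, and each of them crosses $\delta(W_\nu)$. Thus they saturate this cut, each crosses it exactly once, and no other path crosses it.

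Consequently, a path that starts at a source of $C$ and leaves $W_C$ never re-enters a set $W_\nu\supseteq W_C$ that it has left. It lifts to the tower of $C$ and ends at a source in a ring, which has an arc to $\bot$. The paths leaving $W_C$ through an edge $e$ have total weight $y_e$, so they can carry onward all the flow that leaves the core through $e$.

Each path is used at most once in each direction. Every arc out of a ring vertex that copies $e$ therefore carries at most $y_e\le u_e$, and the added cost is at most $2\,c\cdot y$. By integrality of minimum-cost flows, $c\cdot z\le4\,c\cdot y$. ∎

*Proof of Theorem 3.* Use Theorem 1 to compute a grid point $y\in P$ with $c\cdot y\le2\,\mathrm{LP}$. Run Proposition 4 from $x=0$. Whenever the system is nonempty, apply Proposition 11 to $y$ and replace $x$ by $\max(x,z)$.

All iterates are integral. Hence only $O(\log q\cdot\log2k)$ rounds add any cost, and each adds at most $8\,\mathrm{LP}$. At the end, every deficiency is an integer that is at most $2000\sqrt n/M<1$. Therefore $x\in P$. ∎

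## References

- **[AKL+25]** A. Abboud, R. Kyng, J. Li, D. Panigrahi, M. Probst Gutenberg, T. Saranurak, W. Yuan, W. Yuan. Deterministic almost-linear-time Gomory–Hu trees. arXiv:2507.20354.
- **[AKT21]** A. Abboud, R. Krauthgamer, O. Trabelsi. Subcubic algorithms for Gomory–Hu tree in unweighted graphs. STOC 2021.
- **[ALPS23]** A. Abboud, J. Li, D. Panigrahi, T. Saranurak. All-pairs max-flow is no harder than single-pair max-flow: Gomory–Hu trees in almost-linear time. FOCS 2023.
- **[BCK+23]** J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023; arXiv:2309.16629.
- **[CHLP01]** R. Cole, R. Hariharan, M. Lewenstein, E. Porat. A faster implementation of the Goemans–Williamson clustering algorithm. SODA 2001.
- **[CHN+22]** P. Chalermsook, C.-C. Huang, D. Nanongkai, T. Saranurak, P. Sukprasert, S. Yingchareonthawornchai. Approximating $k$-edge-connected spanning subgraphs via a near-linear time LP solver. ICALP 2022; arXiv:2205.14978.
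- **[CKL+22]** L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- **[CQ17]** C. Chekuri, K. Quanrud. Approximating the Held–Karp bound for metric TSP in nearly-linear time. FOCS 2017.
- **[FKPS16]** A. E. Feldmann, J. Könemann, K. Pashkovich, L. Sanità. Fast approximation algorithms for the generalized survivable network design problem. ISAAC 2016; arXiv:1604.07049.
- **[FL12]** J. Fakcharoenphol, B. Laekhanukit. An $O(\log^2k)$-approximation algorithm for the $k$-vertex connected spanning subgraph problem. SIAM J. Comput., 2012.
- **[Fle04]** L. Fleischer. A fast approximation scheme for fractional covering problems with variable upper bounds. SODA 2004.
- **[FS97]** Y. Freund, R. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. J. Comput. Syst. Sci., 1997.
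- **[GB93]** M. Goemans, D. Bertsimas. Survivable networks, linear programming relaxations and the parsimonious property. Math. Program., 1993.
- **[GGP+94]** M. Goemans, A. Goldberg, S. Plotkin, D. Shmoys, É. Tardos, D. Williamson. Improved approximation algorithms for network design problems. SODA 1994.
- **[GGW98]** H. Gabow, M. Goemans, D. Williamson. An efficient approximation algorithm for the survivable network design problem. Math. Program., 1998.
- **[GK02]** N. Garg, R. Khandekar. Fast approximation algorithms for fractional Steiner forest and related problems. FOCS 2002.
- **[GK04]** N. Garg, R. Khandekar. Fractional covering with upper bounds on the variables: solving LPs with negative entries. ESA 2004.
- **[IKN98]** T. Ibaraki, A. Karzanov, H. Nagamochi. A fast algorithm for finding a maximum free multiflow in an inner Eulerian network and some generalizations. Combinatorica, 1998.
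- **[Jai01]** K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. Combinatorica, 2001.
- **[KL78]** A. Karzanov, M. Lomonosov. Systems of flows in undirected networks, 1978 (in Russian). For a statement in English, see H. Hirai, A note on multiflow locking theorem, 2010.
- **[KWY24]** Z. K. Koh, O. Weinstein, S. Yingchareonthawornchai. Approximating the Held–Karp bound for metric TSP in nearly linear work and polylogarithmic depth. arXiv:2411.14745.
- **[LP20]** J. Li, D. Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.
- **[She17]** J. Sherman. Generalized preconditioning and undirected minimum-cost flow. SODA 2017.
- **[Zho26]** Z. Zhou. Minimum-cost $k$-arborescence packing in $\tilde O(km+k^4n)$ time. arXiv:2611.08256.
- **[Zuz23]** G. Zuzic. A simple boosting framework for transshipment. ESA 2023.
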